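\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,geometry,amssymb,amsmath,amsthm,enumerate,cite,hyperref,titlesec}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\titleformat{\section}{\normalfont\scshape\filcenter}{\thesection}{1em}{}
\titleformat{\subsection}{\normalfont\scshape}{\thesubsection}{1em}{}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{The genealogy of the $N$-branching Ornstein--Uhlenbeck process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
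\maketitle

\begin{abstract}
We study $N$ particles on the real line that branch at rate one and move as Ornstein--Uhlenbeck processes with pulling strength $\mu_N$, the leftmost particle being removed at each branching. Assume that $\mu_N\ge(\log N)^{-3+\epsilon}$ and $\mu_N\log N\to\gamma<\infty$. We prove that the genealogy converges to the Bolthausen--Sznitman coalescent if $\gamma=0$, to the Beta$(2-\alpha,\alpha)$-coalescent with $\log\alpha+1/\alpha-1=2\gamma$ if $0<\gamma<\frac12\log2-\frac14$, and to Kingman's coalescent otherwise. We also compute the position of the cloud and the exponent of the coalescence time. This establishes the transition conjectured by Cortines and Mallein, and shows that it occurs for $\mu_N$ of order $1/\log N$ rather than $1/(\log N)^2$.
\end{abstract}

\section{Introduction}

\emph{Branching-selection particle systems} model a population under natural selection. Particles move and reproduce independently on the real line, the position of a particle is read as its fitness, and a selection rule keeps the population size under control. The best known examples are the $N$-branching random walk and the $N$-branching Brownian motion, in which only the $N$ rightmost particles are kept.

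Brunet, Derrida, Mueller and Munier \cite{BDMM07} predicted that such systems have the genealogy of the Bolthausen--Sznitman coalescent, while neutral models lead to Kingman's coalescent \cite{MS01}. The prediction was confirmed for branching Brownian motion with absorption \cite{BBS13} and for a Moran model with beneficial mutations \cite{Sch17}. The speed and the fluctuations of $N$-particle systems were studied in \cite{BG10,Mai16}. Cortines and Mallein \cite{CM17} showed, in an exactly solvable model, that the Bolthausen--Sznitman limit persists when selection is random. This raised the question of which mechanisms produce other coalescents.

In \cite{CM18} they added to the solvable model a force pulling the particles toward the origin. They obtained the Beta-coalescents, which interpolate between the two classical limits \cite{Sch03}. They conjectured that the same family describes branching Ornstein--Uhlenbeck processes with selection, for which no exact solution is available. Another solvable model with a genealogical transition is treated in \cite{SW23}. For fronts with cooperative growth, a transition through the Beta-coalescents was predicted in \cite{BHK21}. It was established in \cite{Tou21,ST23,FST24} for a branching Brownian motion with inhomogeneous branching rate, in which particles do not interact. Kingman's coalescent was obtained for an interacting bistable wave in \cite{EP22}.

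This article determines the genealogy of the model proposed in \cite{CM18}. The \emph{$N$-branching Ornstein--Uhlenbeck process}, or $N$-BOU, with pulling strength $\mu>0$ consists of $N$ particles that evolve as follows.
\begin{enumerate}[i.]
\item Each particle moves independently according to $\dd X=-\mu X\dd t+\dd B$, and splits into two at rate one.
\item At each split, the leftmost of the $N+1$ particles is removed.
\end{enumerate}
We consider the stationary version $(X_t,t\in\mathbb R)$ of this process (see Lemma~\ref{lem:mix}), and write $m_t$ for the position of its leftmost particle. Throughout, $\mu=\mu_N$ satisfies
\begin{equation}\label{eq:hyp}
\mu_N\ge(\log N)^{-3+\epsilon}\ \text{ for some }\epsilon>0,\qquad\lim_{N\to\infty}\mu_N\log N=\gamma\in[0,\infty).
\end{equation}
Our first result locates the cloud of particles.

\begin{theorem}\label{thm:pos}
Let $z_1=-2.338\ldots$ be the largest zero of the Airy function. Under \eqref{eq:hyp},
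\[
\mu_N^{1/3}\Big(m_0-\frac{\sqrt2}{\mu_N}\Big)\longrightarrow\frac{z_1}{\sqrt2}\qquad\text{in probability.}
\]
\end{theorem}

To describe the genealogy, sample $n$ distinct particles uniformly at time $0$. The \emph{ancestral partition} $\Pi^N_n(t)$ of $\{1,\dots,n\}$ groups together the particles that have the same ancestor at time $-t$. Given a probability measure $\Lambda$ on $[0,1]$, the $\Lambda$-coalescent \cite{Pit99} starts from singletons and merges any $k\ge2$ given blocks out of $j$ at rate $\int x^{k-2}(1-x)^{j-k}\Lambda(\dd x)$. For $s\ge0$, let $\alpha(s)\ge1$ be defined by
\[
\log\alpha(s)+\frac1{\alpha(s)}-1=2s,
\]
and let $\gamma_c=\frac12\log2-\frac14=0.0965\ldots$, so that $\alpha(\gamma_c)=2$. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp} and set $\alpha=\alpha(\gamma)$. There is a sequence $(T_N)$ with
\begin{equation}\label{eq:TN}
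\log T_N\sim\frac1{\mu_N}\int_0^{\mu_N\log N}\big(\min(\alpha(s),2)-1\big)\dd s
\end{equation}
such that, for every $n$, the finite-dimensional distributions of $(\Pi^N_n(tT_N),t\ge0)$ converge to those of the $\Lambda_\gamma$-coalescent, where:
\begin{enumerate}
\item if $\gamma=0$, then $\Lambda_\gamma$ is uniform (the Bolthausen--Sznitman coalescent);
\item if $0<\gamma<\gamma_c$, then $\Lambda_\gamma$ is the Beta$(2-\alpha,\alpha)$ distribution;
\item if $\gamma\ge\gamma_c$, then $\Lambda_\gamma$ is the Dirac mass at $0$ (Kingman's coalescent).
\end{enumerate}
\end{theorem}

In the three cases, \eqref{eq:TN} reads respectively
\[
\log T_N\sim\tfrac43\mu_N^{1/2}(\log N)^{3/2},\qquad
\frac{\log T_N}{\log N}\to\frac{\alpha-1/\alpha-2\log\alpha}{2\gamma},\qquad
\frac{\log T_N}{\log N}\to1-\frac{3\log2-2}{2\gamma}.
\]

The conjecture in \cite[Section 3]{CM18} concerns $\mu_N=g/(\log N)^2$. It predicts a Beta$(1-c_g,1+c_g)$-coalescent on a time scale that is regularly varying with index $c_g\in[0,1]$, and simulations suggested that $c_g$ is close to $1$ for $g>1$. Theorem~\ref{thm:main} shows that at this scale the limit is the Bolthausen--Sznitman coalescent for every $g$, with $\log T_N\sim\frac43\sqrt{g\log N}$. The Beta-coalescents appear at the larger scale $1/\log N$, and there the exponent of $T_N$ is strictly smaller than the customary $\alpha-1$. The simulations used $N\le1000$, and for $N=1000$ and $g=1$ the product $\mu_N\log N$ already exceeds $\gamma_c$. We do not treat pulling strengths outside \eqref{eq:hyp}, in particular $\mu=0$.

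The value of $\alpha$ has a simple explanation, similar to the one given in \cite{BHK21,Tou21}. Near a point $x$, the density of particles decays at rate $\theta_+$ and the reproductive value of a particle grows at rate $\theta_-$, where $\theta_\pm=\mu x\pm\sqrt{\mu^2x^2-2}$. Reproductive values thus have a local tail index $\theta_+/\theta_-$. The relevant point is the one where a single particle is worth as much as the whole population, and the index there is $\alpha(\gamma)$.

The main difficulty is the interaction between particles. The selection threshold is random, it makes jumps of order one at the multiple mergers, and lineages must be followed for a time that can be a power of $N$. As in \cite{BBS13,Mai16}, we compare the system with an absorbed branching process and single out the particles that go far ahead. We combine this with three other ingredients. First, the threshold obeys a very strong one-sided bound. Second, \emph{every} tuple of lineages passes through a step at which ancestors are exchangeable, which reduces the genealogy to a model with independent generations. Third, a large family invades in a time much shorter than $1/\mu$, so that the motion of the threshold does not affect its final share.

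\paragraph*{Notation.} We write $L=\log N$ and $a=\mu^{-1/3}$, so that $cL^{1/3}\le a\le L^{1-\epsilon/3}$. Positive constants $c,C$ may change from line to line and do not depend on $N$, which is assumed large. We write $A\asymp B$ if $cB\le A\le CB$. We write $A\lesssim B$ if $A\le L^CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. A quantity is \emph{tiny} if it is at most $\e^{-L^c}$, and \emph{negligible} if it is $O(N^{-K})$ for every $K$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Finally,
\[
t_0=\lceil L^5\rceil,\qquad\tau=\lceil\e^{(\log L)^2}\rceil,\qquad r=\tau^{-30}.
\]
Thus $\tau$ exceeds every power of $L$, while a tiny quantity times a power of $\tau$ is still tiny.

\subsection*{Preliminary results}

We write BOU for the branching Ornstein--Uhlenbeck process without selection. We construct the $N$-BOU inside a BOU, by deleting each removed particle together with its descendants. The remaining particles are called \emph{surviving}. For two configurations, $\xi\preceq\xi'$ means that $\xi[x,\infty)\le\xi'[x,\infty)$ for all $x$. The next lemma adapts the couplings of \cite{BG10,Mai16}.

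\begin{lemma}\label{lem:coupling}
\begin{enumerate}[(i)]
\item Two $N$-BOU can be coupled so that the sup distance between their ranked positions at time $t$ is at most $\e^{-\mu t}$ times the initial one.
\item Let $X$ be an $N$-BOU and $X'$ a BOU whose particles are killed by an adapted rule. If $X'_0\preceq X_0$, they can be coupled so that $X'_t\preceq X_t$ as long as $X'$ has at most $N$ particles. If the rule is killing at a fixed lower barrier and $X_0\preceq X'_0$, they can be coupled so that $X_t\preceq X'_t$ as long as $X'$ has at least $N$ particles.
\end{enumerate}
\end{lemma}

\begin{proof}
Match the particles by rank from the right. Give matched particles the same Brownian motion and the same clock, and match again after each birth or death. Between these events, the difference of two matched particles decays at rate $\mu$. Ranking neither increases the sup distance nor destroys the order. The same holds for duplicating a matched pair and keeping the $N$ rightmost particles on both sides. Killing in the lower process preserves the order, and a particle killed at a barrier in the upper process is its leftmost particle.
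\end{proof}

\begin{lemma}\label{lem:mix}
\begin{enumerate}[(i)]
\item The $N$-BOU has a unique invariant law. From any configuration in $[-N,N]$, the total variation distance to this law at any time $t\ge t_0$ is negligible.
\item For the stationary process, the following holds w.o.p.\ on $[-3\tau,3\tau]$. All particles lie in $[-L^5,L^5]$. In each time interval of length $s\in[\tau^{-300},1]$, there are between $Ns/2$ and $2Ns$ removals, and no lineage moves by more than $L^6\sqrt s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_t$ be the largest absolute position. By a first moment bound, $M_{k+s}\le\e^{-\mu s}M_k+D_k$ for $s\le1$, where $\P(D_k>y)\le CN\e^{-y^2/8}$. Hence first moments are finite. By Lemma~\ref{lem:coupling}(i) the semigroup is a strict Wasserstein contraction, and there is a unique invariant law. Under this law, w.o.p.\ $D_{-1-k}\le L+\sqrt k$ for all $k\ge0$, so $M_0\le C(L\mu^{-1}+\mu^{-3/2})\le L^5/2$. Removals form a Poisson process of rate $N$, so (ii) follows from Poisson and Gaussian tail bounds and a union bound.

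Let $s=\e^{-L^2/10}$. At time $t-s$, the process in (i) and a stationary one are w.o.p.\ within distance $\e^{-L^2/3}$. The probability of a branching in the remaining time is at most $2Ns$. The two Gaussian kernels are at total variation distance at most $C\e^{-L^2/3}\sqrt{N/s}$.
\end{proof}

\paragraph*{Organization of the paper.} Section~\ref{sec:abs} studies the BOU with absorption and the law of its large families. Section~\ref{sec:conv} controls the leftmost particle of the $N$-BOU and gives a criterion for the convergence of its genealogy. In Section~\ref{sec:break} we verify the criterion and prove Theorems~\ref{thm:pos} and~\ref{thm:main}.

\section{Branching Ornstein--Uhlenbeck process with absorption}\label{sec:abs}

\subsection{The spine}

We place an absorbing barrier where it makes the BOU very slightly supercritical. Let
\[
q(x)=\mu^2x^2-\mu-2(1-r),
\]
let $x_0$ be its positive root, and set $d=x_0+a$. Let $f$ be the solution of $f''=qf$ that is positive on $[x_0,\infty)$ and vanishes at $+\infty$, and let $b$ be its largest zero. We normalize $f$ so that $\pi=f^2$ is a probability density on $(b,\infty)$. Let $p$ be the probability density on $(b,\infty)$ proportional to $f\e^{-\mu x^2/2}$, and set
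\[
h=\frac{\pi}{Np},\qquad v=-\frac{f'}f,\qquad\theta=\frac{h'}h=\mu x-v,\qquad\varrho=\int\pi\,(h\wedge1)\,\dd x,
\]
with $h=0$ on $(-\infty,b]$. With $\mathcal L=\frac12\partial^2-\mu x\partial$, we have $\mathcal Lh+h=rh$ and $\mathcal L^*p+p=rp$ on $(b,\infty)$. The \emph{weight} of a set of particles is the sum of $h$ over their positions. Let $\ell$ be the point where $h(\ell)=1$. The Airy scaling in the next lemma also appears in \cite{RS21}.

\begin{lemma}\label{lem:eigen}
\begin{enumerate}[(i)]
\item We have $\theta>0$ and $\theta'\le0$, so that $v'\ge\mu$. On $(x_0,\infty)$ we have $\sqrt q\le v\le\sqrt q+q'/(4q)$.
\item We have $b=x_0+(z_1/\sqrt2+o(1))a$ and $\int(x-b)\pi\le Ca$. For fixed $K$ and $0<y\le Ka$,
\[
\pi(b+y)\asymp\mu y^2,\qquad p(b+y)\asymp y\e^{-\sqrt2y},\qquad Nh(b+y)\asymp\mu y\e^{\sqrt2y}.
\]
\item We have $\ell-b\asymp L$, and $\theta\asymp1$ on $[b+1,\ell+L]$. If $x=\ell+o(L)$, then $\theta(x)\to\vartheta:=\sqrt{2/\alpha}$ and $\mu x\to\nu:=\vartheta/2+1/\vartheta$. Moreover $\log(1/\varrho)$ is equivalent to the right side of \eqref{eq:TN}. In particular $\varrho$ is tiny, and $1/N\lesssim\varrho$.
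\item Let $\ell_0=b+c_0L$, with $c_0$ a small enough constant, and $\bar\pi=\pi[\ell_0,\infty)$. Then $\pi h$ increases on $(b,\ell_0]$, the number $\bar\pi\approx\pi(\ell_0)$ is tiny and at least $N^{-C}$, and
\[
h(\ell_0)\le N^{-c},\qquad\pi(\ell_0)h(\ell_0)\le N^{-c}\varrho .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $v'=v^2-q$, and $v>0$ on $[x_0,\infty)$ by convexity of $f$. If $v<\sqrt q$ at some point, then $v'$ stays below a negative constant afterwards, which is impossible. The function $\bar v=\sqrt q+q'/(4q)$ satisfies $\bar v'\le\bar v^2-q$, so $v$ would blow up if it exceeded $\bar v$. Next, $(h'\e^{-\mu x^2})'=-2(1-r)h\e^{-\mu x^2}$ and $(f^2\theta')'=2\mu\theta f^2$. Integrating from $+\infty$ gives first $\theta>0$ and then $\theta'<0$.

(ii) We have $a^2q(x_0+ay)\to2\sqrt2y$, and $av(d)$ is bounded by (i). Therefore $f(x_0+ay)/f(d)$ converges locally in $C^1$ to the multiple of $\mathrm{Ai}(\sqrt2y)$ that equals $1$ at $y=1$. The bound $v\ge\sqrt q$ controls the tail of $\pi$. Since $\mu x=\sqrt2+O(a^{-2})$ for $x-b\le Ka$, the claims follow.

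(iii) and (iv). For $x\ge x_0$ write $x=x_0\cosh\xi$, so that $\sqrt q=\mu x_0\sinh\xi$. Put $A=\e^{2\xi}$ and $s=\frac12(\log A+1/A-1)$, so that $A=\alpha(s)$. Then
\[
(\mu x-\sqrt q)\,\dd x=\tfrac12\mu x_0^2\,\dd s,\qquad2\sqrt q=(A-1)(\mu x-\sqrt q),\qquad(\mu x_0)^2=2+O(\mu).
\]
On $[d,b+CL]$, the term $q'/(4q)$ is $o(1)$ and has integral $O(\log L)$. Hence, on this interval, $\theta=\sqrt{2/A}+o(1)$ and
\[
\log h=-L+\frac s\mu+O(a),\qquad\log\pi=-\frac1\mu\int_0^s(\alpha(y)-1)\dd y+O(\log L).
\]
In particular $s\sim\mu L$ at $x=\ell$. The function $\log(\pi h)$ is concave, with derivative $\theta-2v=(2-A)\theta+o(1)$. So $\varrho\approx\max\pi(h\wedge1)$, and the maximum is attained where $s\sim\min(\mu L,\gamma_c)$. This gives (iii), using $\alpha(s)-1\sim2\sqrt s$ as $s\to0$ when $\gamma=0$. For (iv), take $c_0$ such that $b+2c_0L\le\ell$ and $A\le3/2$ at $b+2c_0L$.
\end{proof}

The \emph{spine} is the diffusion $\dd Y=-v(Y)\dd t+\dd B$ on $(b,\infty)$. It is reversible with respect to $\pi$, and its paths are monotone in the starting point. Thus, for a functional $\Phi\ge0$ of the path,
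\begin{equation}\label{eq:mono}
\E_x\Phi\le\frac{\E_\pi\Phi}{\pi[x,\infty)}\ \text{ if $\Phi$ is increasing},\qquad\E_x\Phi\le\frac{\E_\pi\Phi}{\pi(b,x]}\ \text{ if $\Phi$ is decreasing}.
\end{equation}
Note that $\pi(b,d]\asymp\pi[d,\infty)\asymp1$.

\begin{lemma}\label{lem:spine}
\begin{enumerate}[(i)]
\item The total variation distance between $\P_x(Y_t\in\cdot)$ and $\pi$ is at most $Ca/\sqrt t$ if $x=d$. It is negligible if $x\le N$ and $t\ge t_0$.
\item Under $\P_\pi$, the probability of visiting $(b,b+y]$ by time $t$ is at most $C\mu(y^3+yt)$ for $y\le a$. The probability of visiting $[x,\infty)$ by time $t$ is at most $C(1+t)\pi[x-1,\infty)$.
\item Let $\sigma$ be the hitting time of $d$. For $x\ge d$, we have $\E_x\sigma\le Ca(x-d)$ and $\P_x(|\sigma-\E_x\sigma|>z)\le C\e^{-cz/a^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $v'\ge\mu$, the distance between two independent spines is dominated, until they meet, by an Ornstein--Uhlenbeck process. From distance $D$, they have not met by time $t$ with probability at most $CD(\mu/(\e^{2\mu t}-1))^{1/2}$.

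(ii) Let $\sigma_A$ be the entrance time of an interval $A$. The function $\E_x\e^{-\sigma_A/t}$ minimizes $\int(F^2+\frac t2F'^2)\pi$ among functions $F$ equal to $1$ on $A$, and the minimum is $\E_\pi\e^{-\sigma_A/t}$. Take $F$ piecewise linear, vanishing beyond $b+2y$ in the first case and below $x-1$ in the second.

(iii) For $F\ge0$ decreasing, since $v$ increases,
\[
\E_x\int_0^\sigma F(Y_t)\dd t=\int_d^x\frac2{\pi(z)}\int_z^\infty F\pi\,\dd y\,\dd z\le\int_d^x\frac{F}{v}\,\dd z .
\]
So $g(x)=\E_x\sigma$ satisfies $0\le g'\le1/v\le Ca$. By It\^o's formula, $\sigma-g(x)=\int_0^\sigma g'(Y)\dd B$. From any starting point, the bracket of this martingale has mean at most $\int_d^\infty q^{-3/2}\le Ca^4$. By Khasminskii's lemma, the bracket divided by $a^4$ has a uniformly bounded exponential moment. The exponential martingale and the Cauchy--Schwarz inequality give the tail bound.
\end{proof}

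\subsection{Moment estimates}

The \emph{absorbed process} is the BOU in which particles are killed at $b$. We use the many-to-one and many-to-two formulas \cite{HR17}. Starting from one particle at $x$, the first one reads
\begin{equation}\label{eq:mto}
\E_x\sum_uh(X_u(t))\,\Phi(X_u(s),s\le t)=\e^{rt}h(x)\,\E_x\Phi(Y_s,s\le t).
\end{equation}
It also holds with $t$ replaced by the first hitting time of a level. Under the measure on the right, ordinary subtrees branch off the spine at rate $2$. In the second formula one sums the product of the weights over ordered pairs of distinct particles. Pairs that split at time $s$ contribute $2h(x)h(Y_s)\dd s$, and continue as two independent spines, up to factors of the form $\e^{rt}$. These factors are $1+O(\tau^{-29})$ for $t\le3\tau$. Set
\[
V_t(x)=h(x)\sum_{k=0}^{\lceil t\rceil}\E_x\Big[\sup_{[k,k+1]}(h\wedge1)(Y)\Big].
\]

\begin{lemma}\label{lem:mom}
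Let $1\le t\le3\tau$. The function $V_t/h$ is nondecreasing, and for $b<x\le N$,
\begin{equation}\label{eq:V}
N\!\int V_tp\le Ct\varrho,\qquad V_t(x)\le\frac{Ct\varrho\,h(x)}{\pi[x,\infty)},\qquad V_t(x)\le V_{t_0}(x)+Ct\varrho\,h(x).
\end{equation}
The weight $Z^+$ at time $t$ of the absorbed process started from any $x>b$ satisfies $\E[(Z^+)^2\wedge Z^+]\le CV_t(x)$.

Consider next independent absorbed families, started from independent points $x_j$ and run for times at most $t$. Let $S$ be the weight of the final particles that have a given property, depending only on their own family. Then
\begin{equation}\label{eq:conc}
\E[(S-\E S)^2\wedge1]\le C\sum_j\E V_t(x_j).
\end{equation}
The same holds if each of these particles is counted with a coefficient between $0$ and its weight.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:spine}(ii), $\E_\pi\sup_{[0,1]}(h\wedge1)(Y)\le C\int(h\wedge1)(x+1)\pi(x)\dd x\le C\varrho$. This gives the first bound in \eqref{eq:V}. The other two follow from \eqref{eq:mono} and Lemma~\ref{lem:spine}(i).

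Let $Z'$ be the weight of the particles whose lineage stayed below $\ell$. The many-to-one and many-to-two formulas give $\E[Z^+-Z']\le CV_t(x)$ and $\E[Z'^2]\le CV_t(x)$. It remains to note that $(Z^+)^2\wedge Z^+\le4Z'^2+2(Z^+-Z')$. For \eqref{eq:conc}, split the contribution of each family according to whether its total weight exceeds $1$, and use $(y+z)^2\wedge1\le2y^2+2|z|$.
\end{proof}

\subsection{The size of an excursion}

Start a BOU from $x\ge d$ and stop each particle when it hits $d$. We call the stopped tree an \emph{excursion}, and its leaves \emph{returns}. Let $W$ be the total weight of the returns, that is, $h(d)$ times their number. By \eqref{eq:mto} and Lemma~\ref{lem:spine}(iii), $W$ is finite, and $\E_xW\sim h(x)$ uniformly for $x\le b+CL$.

\begin{proposition}\label{prop:W}
Let $\Xi=\E_{\ell_0}[1-(1+W)\e^{-W}]$ and $\chi=W/(1+W)$. Then $\Xi\approx h(\ell_0)\varrho/\bar\pi$. Moreover, there is a constant $c_\gamma>0$ such that $\Xi^{-1}x^2\,\P_{\ell_0}(\chi\in\dd x)$ converges weakly on $[0,1]$ to $c_\gamma\Lambda_\gamma$.
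\end{proposition}

\begin{proof}
All estimates are uniform for $\lambda$ in compact subsets of $(0,\infty)$. Let
\[
\phi=\phi_\lambda(x)=1-\E_x\e^{-\lambda W},\qquad\psi=\psi_\lambda(x)=\E_x[W\e^{-\lambda W}],\qquad\omega=\pi/h^2\propto\e^{-\mu x^2}.
\]
The function $\phi$ increases in $x$ and is concave in $\lambda$. We have $\lambda\psi\le\phi\le1$, and $\phi\le2\lambda h$ on $[d,b+CL]$. The branching property gives $\mathcal L\phi+\phi-\phi^2=0$ and $\mathcal L\psi+(1-2\phi)\psi=0$. Therefore $(\omega(\phi'\psi-\psi'\phi))'=-2\omega\phi^2\psi$. This Wronskian vanishes at infinity, because $\phi$ and $\psi$ are bounded and their derivatives grow at most linearly. Integrating twice, we obtain
\begin{equation}\label{eq:wronsk}
1-\frac{\lambda\psi(x)}{\phi(x)}=O(h(d))+\int_d^x\frac{2\lambda J_\lambda(z)}{\omega(z)\phi(z)^2}\dd z,\qquad J_\lambda(z):=\int_z^\infty\omega\phi^2\psi .
\end{equation}

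\step{Step 1: location of the front of $\phi$.} The function $D=\theta-\phi'/\phi$ satisfies $D'=2vD+D^2+2r-2\phi$. Thus $D'\ge D^2-2\phi$ wherever $D\ge0$. Since $D$ does not blow up,
\begin{equation}\label{eq:D}
D(x)\le\max\big(2\sqrt{\phi(x+z)},\,2/z\big)\qquad\text{for all }x\ge d,\ z>0.
\end{equation}
Fix a small constant $\kappa$, and let $y_\lambda$ be the point where $\phi=\kappa^2$, or $+\infty$ if there is none. By \eqref{eq:D}, $D\le2\kappa$ on $[d,y_\lambda-1/\kappa]$. Recall that $\phi(d)\sim\lambda h(d)$ and that $\theta\ge c$ on $[d,\ell+L]$. If $y_\lambda>\ell+L$, we would get $\phi(\ell+L/2)\ge\e^{cL-C\kappa L}>1$. Hence $y_\lambda\le\ell+L$, and
\begin{equation}\label{eq:decay}
\phi(y_\lambda-z)\le C\e^{-cz},\qquad D(y_\lambda-z)\le C/(1+z)\qquad(0\le z\le y_\lambda-d),
\end{equation}
where the second bound follows from the first and \eqref{eq:D}. Integrating it shows that $\phi\approx h$ on $[d,y_\lambda]$. Hence $\ell-C\le y_\lambda\le\ell+C\log L$. Concavity in $\lambda$ and \eqref{eq:decay} also give $|y_\lambda-y_1|\le C$.

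Any local limit of $\phi_\lambda(y_\lambda+\cdot)$ is a nondecreasing solution of $\frac12w''-\nu w'+w-w^2=0$ with values in $[0,1]$ and $w(0)=\kappa^2$. We use the following classical facts on F-KPP travelling waves \cite{Har99,Kyp04}. For $\nu\ge\sqrt2$ this solution is unique. As $z\to-\infty$, it satisfies $w(z)\sim C\e^{\vartheta z}$ if $\nu>\sqrt2$, and $w(z)\sim C|z|\e^{\vartheta z}$ if $\nu=\sqrt2$. Thus $\phi_\lambda(y_\lambda+\cdot)\to w$ locally in $C^1$.

\step{Step 2: linearity in $\lambda$ behind the front.} We claim that for large fixed $K$,
\begin{equation}\label{eq:UI}
1-\lambda\psi/\phi\le CK^{-1/2}+o(1)\qquad\text{on }[d,y_\lambda-K].
\end{equation}
The function $F=\phi\sqrt\omega$ satisfies $F''=(q-2r+2\phi)F\ge0$ on $[d,\infty)$, so it is convex and decreasing. Let $k=-F'/F$. Then $k(y_\lambda)\to\nu-w'(0)/w(0)$, which is positive because $w\e^{-\nu z}$ is strictly convex and vanishes at $+\infty$. As $k'\le k^2$, we get $1/k(y)\le C+y_\lambda-y$ for $y\le y_\lambda$. By convexity, $F(z)\ge F(y)(1+k(y)(y-z))$ for $z\le y$.

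For $x\le y_\lambda-K$, the integral in \eqref{eq:wronsk} is at most
\[
2\int_d^\infty\phi(y)F(y)^2\int_d^{x\wedge y}F(z)^{-2}\dd z\,\dd y .
\]
Put $y'=y_\lambda-K^{1/4}$. The range $y\le y'$ contributes at most $2\int_d^{y'}\phi/k\le CK^{-1/2}$, by \eqref{eq:decay}. For the range $y>y'$, use $\int_{y'}^\infty\phi F^2\le CF(y')^2$ together with
\[
\int_d^xF^{-2}\le\frac{1}{F(y')^2k(y')^2(y'-x)}\le\frac{CK^{-1/2}}{F(y')^2}.
\]
This proves \eqref{eq:UI}. Integrating it in $\lambda$ gives
\begin{equation}\label{eq:lin}
\phi_\lambda=\lambda\phi_1\big(1+O(K^{-1/2})+o(1)\big)\qquad\text{on }[d,y_1-K].
\end{equation}
Comparing with the tail of $w$, we find $y_1-y_\lambda\to\vartheta^{-1}\log\lambda$. So $\phi_\lambda(y_1+z)\to w(z+\vartheta^{-1}\log\lambda)$. By concavity, $\psi_\lambda(y_1+z)$ converges to the derivative in $\lambda$ of this limit.

\step{Step 3: scaling of $J$.} Note that $\omega(y_1+z)/\omega(y_1)\to\e^{-2\nu z}$ and $2\nu/\vartheta=1+\alpha$. Suppose first that $\alpha<2$. The logarithmic derivative of $\omega\phi^3$ is $\theta-2v-3D$. It is at least $c$ on $[d,y_\lambda-C]$, by \eqref{eq:decay} and because $\theta-2v$ is decreasing and close to $(2-\alpha)\vartheta$ at $y_\lambda$. By dominated convergence,
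\[
\frac{J_\lambda(d)}{\omega(y_1)}\longrightarrow\frac1{\lambda\vartheta}\int\e^{-2\nu z}(w^2w')(z+\vartheta^{-1}\log\lambda)\dd z=C\lambda^\alpha .
\]
Suppose now that $\alpha\ge2$. For each $K$, Fatou's lemma gives $\omega(y_1)^{-1}\int_d^{y_1-K}\omega\phi_1^3\to\infty$, while $J_\lambda(y_1-K)=O(\omega(y_1))$. We can then apply \eqref{eq:UI} and \eqref{eq:lin}. In both cases, $J_\lambda(d)/J_1(d)\to\lambda^{\alpha\wedge2}$.

We also have $J_1(d)\approx\varrho$. The upper bound follows from $\phi\le C(h\wedge1)$, and the lower bound from $\psi\approx\phi\approx h$ on $[d,y_1-K]$. By Lemma~\ref{lem:eigen}(iv), $J_\lambda(z)\sim J_\lambda(d)$ uniformly for $z\le\ell_0$, and $h(d)\lesssim N^{-c}\varrho$. Hence \eqref{eq:wronsk} and \eqref{eq:lin} yield
\[
\E_{\ell_0}[1-(1+\lambda W)\e^{-\lambda W}]=(\phi-\lambda\psi)(\ell_0)\sim2J_\lambda(d)\,\phi_1(\ell_0)\int_d^{\ell_0}\frac{\dd z}{\omega\phi_1^2}.
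\]
It follows that $\Xi\approx h(\ell_0)\varrho/\bar\pi$, and that the left side divided by $\Xi$ tends to $\lambda^{\alpha\wedge2}$.

\step{Step 4: conclusion.} With $y=x/(1-x)$, the function $x^{-2}(1-(1+\lambda y)\e^{-\lambda y})$ extends to a continuous positive function on $[0,1]$. So the measures in the statement have bounded mass, and any limit point integrates this function to $\lambda^{\alpha\wedge2}$. Letting $\lambda\to0$ excludes an atom at $1$. Differentiating in $\lambda$ gives a Laplace transform, so the limit point is unique. For $\alpha\ge2$, it is a multiple of the Dirac mass at $0$. For $\alpha<2$, it is $x^2$ times the image of $Cy^{-1-\alpha}\dd y$, that is, $Cx^{1-\alpha}(1-x)^{\alpha-1}\dd x$.
\end{proof}

\section{Convergence of the ancestral partition process}\label{sec:conv}

From now on $X$ is the stationary $N$-BOU, $Z_t$ is the weight of $X_t$, and $x_1,\dots,x_N$ are the positions at time $0$. Set $\delta_0=r^2$ and $\delta_1=\tau^{-20}$.

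\subsection{The leftmost particle}

\begin{proposition}\label{prop:stat}
\begin{enumerate}[(i)]
\item With overwhelming probability, $m_t\ge b+\delta_0/2$ for all $|t|\le2\tau$, and $Z_t\ge1-\delta_1$ for all integers $|t|\le2\tau$.
\item There is a set $\mathcal X$ of configurations in $(b,L^5]$ such that $X_0\in\mathcal X$ w.o.p.\ and, for every nondecreasing $F\ge0$,
\[
\E\Big[\sum_jF(x_j);X_0\in\mathcal X\Big]\le(1+3\delta_1)N\int Fp .
\]
\item For $4\delta_1\le y\le1$, we have $\P(Z_0>1+y)\lesssim\varrho/y^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: capped families.} Start an absorbed family from one particle with law $p$, and let $Z^+_t$ be its weight. At time $t\le3t_0$, it has mean size $\e^{rt}$ and mean weight $\e^{rt}/N$. We \emph{cap} it by two rules: a particle is killed when it enters $(b,b+\delta_0]$, and the whole family is killed when $Z^+$ exceeds $\kappa_0=\e^{-(\log L)^3}$.

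By Lemma~\ref{lem:spine}(ii), the first rule removes a mean weight $\lesssim\delta_0/N$. Treating separately the particles that end below $b+\delta_0^{1/3}$, we see that it removes a mean number $\lesssim\delta_0^{2/3}$ of particles. By Doob's inequality and Lemma~\ref{lem:mom}, the second rule removes a mean weight at most
\[
\E\Big[Z_t^+;\sup_{s\le t}Z_s^+>\kappa_0\Big]\le C\,\E[Z_t^+;Z_t^+>\kappa_0/4]\lesssim\frac{\varrho}{N\kappa_0}.
\]
Each remaining particle has weight at least $c\mu\delta_0/N$. So a capped family has mean weight at least $(1-o(r))/N$, and its mean size $n(t)$ satisfies
\[
\e^{rt}-o(r)\le n(t)\le\e^{rt}.
\]
Its weight is at most $\kappa_0$ and its size is at most $CN\kappa_0/(\mu\delta_0)$.

Take between $N/2$ and $2N$ independent capped families, and consider the grid $\delta_0^5\N\cap[0,3t_0]$. By Bernstein's inequality, w.o.p.\ at every grid time, the total weight and the total size divided by $N$ are within $\delta_0^5$ of their means. Moreover, w.o.p.\ in each grid step there are at most $C\delta_0^5N$ births and no lineage moves by $\delta_0$.

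\step{Step 2: upper comparison.} Take $\lceil(1+\delta_1)N\rceil$ families. By Step 1, the absorbed process they form w.o.p.\ keeps at least $N$ particles up to time $t_0$. By Lemmas~\ref{lem:coupling} and~\ref{lem:mix}, its configuration at time $t_0$ can be coupled with $X_0$ so as to dominate it w.o.p. This configuration has intensity $\e^{rt_0}\lceil(1+\delta_1)N\rceil p$. Now (iii) follows from \eqref{eq:conc}. For (ii), let $\mathcal X$ consist of the configurations in $(b,L^5]$ given which domination holds with probability at least $1-1/N$. It contains $X_0$ w.o.p., once (i) is proved.

\step{Step 3: lower comparison.} Let $t^*$ maximize $n$ over the grid. As $n$ exceeds $\e^{2rt_0}$ at the last grid point, $t^*\ge t_0$. Take $\lfloor(1-\delta_0^4)N/n(t^*)\rfloor$ capped families. With overwhelming probability they never have more than $N$ particles in total. At time $t^*$, they have weight at least $1-\delta_1$ and at least $(1-2\delta_0^4)N$ particles, all above $b+\delta_0$. By Lemmas~\ref{lem:coupling} and~\ref{lem:mix}, w.o.p.\ $Z_0\ge1-\delta_1$ and $X_0$ has at most $2\delta_0^4N$ particles below $b+\delta_0$.

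These low particles have w.o.p.\ at most $4\delta_0^4N$ descendants at time $\delta_0^3$, whereas at least $\delta_0^3N/2$ removals occur by then. So one removal concerns a descendant of a particle that was above $b+\delta_0$. At that moment, all surviving particles are above $b+\delta_0-L^6\delta_0^{3/2}$, by Lemma~\ref{lem:mix}(ii). They remain above $b+\delta_0/2$ during $[\delta_0^3,2\delta_0^3]$. Stationarity and a union bound give (i).
\end{proof}

Let $\mathcal E$ be the intersection of the events in Lemma~\ref{lem:mix}(ii) and Proposition~\ref{prop:stat}(i). On $\mathcal E$, the $N$-BOU is contained in the absorbed process started from any earlier configuration, within the time interval $[-2\tau,2\tau]$. This inclusion also gives an upper bound on $m_t$.

\begin{lemma}\label{lem:calm}
Let $\tau^{-3}\le\delta\le\tau^{-1/20}$ and $t_0\le t\le\tau$. Let $\mathcal N_s$ be the number of particles above $b+\delta/2$ at time $s$ in the absorbed process started from $X_0$. There is $c_1>0$ such that the following hold.
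\begin{enumerate}[(i)]
\item Outside an event of probability $\lesssim t^2\delta^{-9}\varrho$, we have $\mathcal N_s\le(1-2c_1\delta^2)N$ for all $s\le t$ in the grid $t_0+\delta^3\{0,1,\dots\}$.
\item On $\mathcal E$, if $s\le\tau$ and $\mathcal N_s\le(1-c_1\delta^2)N$, then $m\le b+\delta$ on $[s,s+\delta^3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Proposition~\ref{prop:stat}, we may assume that $X_0\in\mathcal X$ and $Z_0\le1+\delta^3$. By \eqref{eq:mto} and Lemma~\ref{lem:spine}(i), the conditional mean of $\mathcal N_s$ is $\e^{rs}Z_0Np[b+\delta/2,\infty)$ up to a negligible error. This is at most $(1-3c_1\delta^2)N$ for a suitable $c_1$. Apply \eqref{eq:conc} to $h(b+\delta/2)\mathcal N_s$. A deviation of $\mathcal N_s$ by $c_1\delta^2N$ has probability $\lesssim t\delta^{-6}\varrho$, and there are at most $t\delta^{-3}$ grid times.

(ii) At least $c_1\delta^2N$ surviving particles are below $b+\delta/2$ at time $s$. During $[s,s+\delta^3]$ there are at most $2\delta^3N$ removals, and no lineage moves by more than $L^6\delta^{3/2}\le\delta/2$.
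\end{proof}

\subsection{Reduction to a model with independent generations}

The \emph{paintbox} of a time interval $[s,s+t]$ is the vector $\eta=(\eta_i)_{i\le N}$, where $\eta_i$ is the fraction of $Z_{s+t}$ carried by the surviving descendants of the $i$th particle of $X_s$. (It is defined arbitrarily if $Z_{s+t}=0$.) With $\|\cdot\|$ the Euclidean norm, Lemma~\ref{lem:mom} and Proposition~\ref{prop:stat} give
\begin{equation}\label{eq:eta2}
\E\|\eta\|^2\le Ct\varrho\qquad\text{for integers }1\le t\le\tau .
\end{equation}
Fix the sample size $n$. Let $\mathsf P_\eta$ be the following transition matrix on partitions of $\{1,\dots,n\}$: the blocks choose independent labels with law $\eta$, and blocks with the same label merge. By inclusion-exclusion, its entries are polynomials in the sums $\sum_i\eta_i^k$, $2\le k\le n$. Therefore
\begin{equation}\label{eq:lip}
|\mathsf P_\eta-\mathsf P_{\eta'}|\le C\|\eta-\eta'\|(\|\eta\|+\|\eta'\|).
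\end{equation}
Let $t_1=\lceil L^{3n+8}\rceil$, and write $\Pi[s]$ for the partition of the sample according to ancestors at time $s$. The next lemma shows that the lineages choose their families according to the paintbox, whatever happens later.

\begin{lemma}\label{lem:buffer}
Suppose that the sample is taken at a time at least $2t_1$, and let $\eta$ be the paintbox of $[-\tau,0]$. Let $G$ be a function of the sample and of the evolution after time $t_1$. Let $g$ be a function on partitions, which may depend on the evolution before time $0$. If $|G|,|g|\le1$, then
\[
\big|\E\big[G\,\big(g(\Pi[-\tau])-\mathsf P_\eta g(\Pi[t_1])\big)\big]\big|\lesssim\tau^{19/20}\varrho .
\]
\end{lemma}

\begin{proof}
In Steps 1 to 3 we let $t\in\{t_1,\tau\}$, and $\eta$ is the paintbox of $[-t,0]$. The \emph{class} of a particle is its ancestor at time $-t$. Let $\delta=\tau^{-1/20}$. Let $\mathcal C$ be the event that $\mathcal E$ holds, that $X_{-t},X_{-t_0},X_0\in\mathcal X$, that $Z_{-t_0},Z_0\le2$, and that $m\le b+\delta$ on $[0,t_1]$. Lemma~\ref{lem:calm}, applied from time $-t_0$, gives $\P(\mathcal C^c)\lesssim\tau^{9/20}\varrho$.

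\step{Step 1: refreshed particles.} We use a splitting in the style of Doeblin and Nummelin. Let $I_0=[b+2,b+3]$. For a particle at $x\in I_0$, consider the event that during one unit of time it does not branch and stays above $b+1$. On this event, its final position has a density $k_x(y)$ that is bounded below on $I_0$ by a constant $c_*>0$. For each integer $k\in[t_0,t_1-1]$, if a particle does this during $[k,k+1]$ and ends at $y\in I_0$, we declare it \emph{refreshed at step $k$} with probability $c_*/k_x(y)$. Thus each particle in $I_0$ is refreshed with probability $c_*$, and then its endpoint is uniform in $I_0$.

Let $O_k$ be the event that all removals during $[k,k+1]$ occur at or below $b+1$. Let $\mathcal G_k$ be the $\sigma$-field generated by:
\begin{itemize}
\item the evolution up to time $k$, and the set $\mathcal R_k$ of particles of $X_k$ that are refreshed at step $k$;
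\item the subtrees during $[k,k+1]$ of the other particles of $X_k$, and the unordered endpoints of $\mathcal R_k$;
\item the evolution after time $k+1$ and the sample, with particles identified by their positions.
\end{itemize}
One can decide whether $O_k$ holds by running the selection among the particles that are not refreshed, so $O_k\in\mathcal G_k$. On $O_k$, the first two items determine $X_{k+1}$. Hence, on $O_k$ and given $\mathcal G_k$, the bijection between $\mathcal R_k$ and its endpoints is uniform.

Take one lineage for each block of $\Pi[t_1]$. Let $D_k$ be the event that $O_k$ holds and that, at time $k+1$, these lineages are distinct endpoints of $\mathcal R_k$. The events $D_k^*=D_k\setminus\bigcup_{k'>k}D_{k'}$ are disjoint, and $D_k^*\in\mathcal G_k$. On $D_k^*$ and given $\mathcal G_k$, \emph{the lineages at time $k$ are a uniform sample without replacement from $\mathcal R_k$}.

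\step{Step 2: some $D_k$ occurs.} We claim that
\begin{equation}\label{eq:someD}
\P\big(\mathcal C,\ \Pi[0]=\Pi[t_1],\ \text{no $D_k$ occurs}\big)\quad\text{is negligible.}
\end{equation}
On this event there are, for some $n'\le n$, $n'$ particles at time $t_1$ with distinct ancestors at time $0$, whose lineages are never all refreshed at the same step. Each has weight at least $N^{-2}$. By \eqref{eq:mto}, the expected number of such tuples is at most $CN^{2n}$ times the probability that $n'$ independent spines are never all refreshed at the same step.

A spine in $I_0$ is refreshed with probability at least $c$, and $\pi(I_0)\asymp\mu$. By Lemma~\ref{lem:spine}(i), steps separated by a time $t_0$ give independent trials, up to a negligible error. Each trial succeeds with probability at least $(c\mu)^n\ge L^{-3n}$, and there are at least $L^{3n+2}$ trials. This proves \eqref{eq:someD}.

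\step{Step 3: the classes in $\mathcal R_k$.} Let $\hat\eta^k_i$ be the proportion of class $i$ in $\mathcal R_k$, with $\hat\eta^k=\eta$ if $\mathcal R_k$ is empty. We claim that
\begin{equation}\label{eq:hat}
\E\|\hat\eta^k-\eta\|^2\lesssim(\tau^{9/20}+\tau^{-1/10}t)\varrho,\qquad\P(|\mathcal R_k|<cN)\lesssim\tau^{9/20}\varrho .
\end{equation}
Let $Z_s(i)$ be the weight of class $i$ in $X_s$. We count particles in units of $c_*Np(I_0)\asymp N$, and define three counts for class $i$:
\begin{itemize}
\item $s_i$ counts the particles of $\mathcal R_k$;
\item $s_i^+$ counts the particles refreshed at step $k$ in the absorbed process started from $X_0$;
\item $l_i$ counts the particles in $I_0$ at time $k$, in the absorbed process started from $X_{-t_0}$, whose lineage visits $(b,b+\delta]$ during $[0,k]$.
\end{itemize}
On $\mathcal C$ we have $0\le s_i^+-s_i\le l_i$. By \eqref{eq:mto} and Lemma~\ref{lem:spine}, the mean of $s_i^+$ given the past at time $0$ is $Z_0(i)(1+O(rt_1))$. The mean of $l_i$ given the past at time $-t_0$ is $\lesssim\delta Z_{-t_0}(i)$. Let $e_i$ and $e_i'$ be the deviations of $s_i^+$ and $l_i$ from these conditional means. On $\mathcal C$,
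\[
|s_i-Z_0(i)|\le|e_i|+|e_i'|+L^C\delta\,(Z_0(i)+Z_{-t_0}(i)).
\]
By \eqref{eq:conc} and Proposition~\ref{prop:stat}(ii), $\E[\ind_{\mathcal C}\sum_i(e_i^2\wedge1+e_i'^2\wedge1)]\lesssim\varrho$. By Lemma~\ref{lem:mom}, $\E[\ind_{\mathcal C}\sum_i(Z_0(i)+Z_{-t_0}(i))^2]\le Ct\varrho$.

The same argument with all classes merged shows that $|\sum_is_i-Z_0|\lesssim\delta$ on $\mathcal C$, outside an event of probability $\lesssim\delta^{-2}\varrho$. When this bound holds, $|\mathcal R_k|\ge cN$ and $|\hat\eta^k_i-\eta_i|\le C(|s_i-Z_0(i)|\wedge1)+L^C\delta\eta_i$. This proves \eqref{eq:hat}.

\step{Step 4: conclusion.} First take $t=t_1$. On $D_k^*$, two given lineages belong to the same class with conditional probability at most $\|\hat\eta^k\|^2$. By \eqref{eq:eta2}, \eqref{eq:someD} and \eqref{eq:hat},
\[
\P(\Pi[0]=\Pi[t_1],\ \Pi[-t_1]\ne\Pi[0])\lesssim\tau^{9/20}\varrho .
\]
Applying this bound to each pair of sampled particles, with time shifted by $t_1$, gives $\P(\Pi[0]\ne\Pi[t_1])\lesssim\tau^{9/20}\varrho$. So the probability that no $D_k$ occurs is $\lesssim\tau^{9/20}\varrho$.

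Now take $t=\tau$. The variables $G$, $g$, $\eta$, $\hat\eta^k$ and $\Pi[t_1]$ are $\mathcal G_k$-measurable. On $D_k^*$,
\[
\E[g(\Pi[-\tau])\mid\mathcal G_k]=\mathsf P_{\hat\eta^k}g(\Pi[t_1])+O(1/|\mathcal R_k|).
\]
By \eqref{eq:eta2}, \eqref{eq:lip}, \eqref{eq:hat} and the Cauchy--Schwarz inequality, $\E|\mathsf P_{\hat\eta^k}-\mathsf P_\eta|\lesssim\tau^{19/20}\varrho$. We conclude by summing over the at most $t_1$ values of $k$, and using $1/N\lesssim\varrho$.
\end{proof}

We obtain a criterion of the same form as those for exchangeable models in \cite{MS01,CM17}.

\begin{proposition}\label{prop:crit}
Let $\eta$ be the paintbox of $[0,\tau]$. Suppose that there are a probability measure $\Lambda$ on $[0,1]$ and a sequence $\varsigma\approx\tau\varrho$ such that, for all $k\ge2$,
\begin{equation}\label{eq:crit}
\frac1\varsigma\,\E\sum_i\eta_i^k\to\int x^{k-2}\Lambda(\dd x),\qquad\frac1\varsigma\,\E\sum_{i\ne j}\eta_i^2\eta_j^2\to0.
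\end{equation}
Then the finite-dimensional distributions of $(\Pi^N_n(t\tau/\varsigma),t\ge0)$ converge to those of the $\Lambda$-coalescent.
\end{proposition}

\begin{proof}
Under $\mathsf P_\eta$, a merger of exactly $k$ given blocks out of $j$ has probability $\sum_i\eta_i^k(1-\eta_i)^{j-k}$, up to an error $O(\sum_{i\ne i'}\eta_i^2\eta_{i'}^2)$. The same error term bounds the probability of simultaneous mergers. Hence $\E\mathsf P_\eta=\mathrm{Id}+\varsigma(\mathsf Q+o(1))$, where $\mathsf Q$ is the generator of the $\Lambda$-coalescent.

Take the sample at time $0$. Let $s_j=-t_1-j(\tau+t_1)$, and for $j\ge1$ let $\eta^j$ be the paintbox of $[s_j,s_j+\tau]$. On $\mathcal E\cap\{Z_0\le2\}$, a family carrying a fraction $y$ of $Z_0$ has at most $\tau^{61}yN$ members. So by \eqref{eq:eta2}, $\Pi[s_0]$ consists of singletons with probability tending to $1$.

Consider the expectation of a product of bounded functions of finitely many $\Pi[s_j]$, with $j=O(1/\varsigma)$. By Lemma~\ref{lem:buffer}, we may replace $g(\Pi[s_j])$ by $\mathsf P_{\eta^j}g(\Pi[s_{j-1}])$ at a cost $o(\varsigma)$, even if $g$ depends on the older paintboxes. We do so successively, starting from the oldest interval, at a total cost $o(1)$. The intervals are separated by gaps of length $t_1\ge t_0$. By Lemma~\ref{lem:mix}, the paintboxes are thus i.i.d.\ up to a negligible error in total variation. Each $\mathsf P_{\eta^j}$ can therefore be replaced by $\E\mathsf P_\eta$, and $(\E\mathsf P_\eta)^{\lfloor t/\varsigma\rfloor}\to\e^{t\mathsf Q}$. Since $t_1=o(\tau)$ and the partitions are monotone in time, the result follows.
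\end{proof}

\section{Breakout representation of the paintbox}\label{sec:break}

In this section $\eta$ is the paintbox of $[0,\tau]$, and the absorbed process starts from $X_0$. Let $\mathcal A=\{X_0\in\mathcal X,\ Z_0\le2\}$, so that $\P(\mathcal A^c)\lesssim\varrho$.

An \emph{entrance} is a particle of the absorbed process, taken at the first time its lineage is in $[\ell_0,\infty)$. An entrance $u$ is a \emph{breakout} if this time $t_u$ belongs to $[2t_0,\tau-2t_0]$. Let $\eta_u$ be the fraction of $Z_\tau$ carried by the surviving descendants of $u$. We define a finite measure by
\[
\M(\Phi)=\E\Big[\ind_{\mathcal A}\sum_{u\text{ breakout}}\Phi(u)\Big].
\]
Under $\M/\M(1)$, the subtree of $u$ is a BOU started from $\ell_0$, independent of $X_0$ and of the rest of the tree. We denote by $W$ the weight of the returns of its excursion, and set $\chi=W/(1+W)$.

\begin{lemma}\label{lem:dec}
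We have $\M(1)\approx\tau\bar\pi/h(\ell_0)$, and $\M(\ind_{\mathcal E^c})$ is negligible. For $k\ge2$,
\[
\Big|\E\sum_i\eta_i^k-\M(\eta_u^k)\Big|\lesssim\varrho,\qquad\E\sum_{i\ne j}\eta_i^2\eta_j^2\lesssim\varrho .
\]
\end{lemma}

\begin{proof}
Let $\sigma_0$ be the entrance time of the spine in $[\ell_0,\infty)$. By \eqref{eq:mto},
\begin{equation}\label{eq:M1}
\M(1)\sim\frac1{h(\ell_0)}\,\E\Big[\ind_{\mathcal A}\sum_jh(x_j)\P_{x_j}(2t_0\le\sigma_0\le\tau-2t_0)\Big].
\end{equation}
By Lemma~\ref{lem:spine}, the probabilities in \eqref{eq:M1} are at most $C\tau\bar\pi$. Looking at the spine at the multiples of $t_0$ gives $\P_x(\sigma_0\le\tau/2)\ge c\tau\bar\pi/t_0$. For $x\le d$, \eqref{eq:mono} gives $\P_x(\sigma_0\le2t_0)\le Ct_0\bar\pi$, which is much smaller. By Proposition~\ref{prop:stat}, the particles below $d$ have expected weight at least $c$ on $\mathcal A$. This proves the first claim. By the many-to-two formula, the number of breakouts has second moment at most $N^C$ on $\mathcal A$. The second claim follows by the Cauchy--Schwarz inequality.

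From now on we work on $\mathcal A\cap\mathcal E$, where $\eta_i$ and $\eta_u$ are at most twice the corresponding weights in the absorbed process. Pick $k$ particles of $X_\tau$ independently, proportionally to their weights. If they have the same ancestor at time $0$ but do not all descend from the same breakout, then the same holds for two of them. Hence
\[
0\le\sum_i\eta_i^k-\sum_u\eta_u^k\le C\Big(\sum_i\eta_i^2-\sum_u\eta_u^2\Big).
\]
The right side accounts for pairs of two kinds. In the first kind, the common part of the two lineages stays below $\ell_0$. By the many-to-two formula and Proposition~\ref{prop:stat}(ii), such pairs contribute at most $C\tau\int\pi\,(h\wedge h(\ell_0))\le\varrho$ in expectation.

In the second kind, both particles descend from an entrance that is not a breakout. Such an entrance at position $x$ contributes at most $CV_\tau(x)$. By \eqref{eq:V} and Proposition~\ref{prop:stat}(ii), the entrances at time $0$ contribute at most $C(t_0+\tau\bar\pi)\varrho$ in total. The others occur at $\ell_0$, during $(0,2t_0)$ or $(\tau-2t_0,\tau]$. Their expected number is $\lesssim\bar\pi/h(\ell_0)$, by Lemma~\ref{lem:spine} and Proposition~\ref{prop:stat}(ii). Also $V_\tau(\ell_0)\lesssim h(\ell_0)\varrho/\bar\pi$ by \eqref{eq:V}. This proves the third claim.

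Finally, the absorbed families are independent given $X_0$. So the conditional mean of $\ind_{\mathcal E}\sum_{i\ne j}\eta_i^2\eta_j^2$ is at most
\[
C\Big(\sum_jV_\tau(x_j)\Big)^2\wedge1\le C(\tau\varrho)^2+C\sum_jV_{t_0}(x_j)\qquad\text{on }\mathcal A,
\]
whose expectation is $\lesssim\varrho$.
\end{proof}

The next proposition describes the effect of selection on a large family: a family that returns with weight $W$ ends up with the share $W/(1+W)$.

\begin{proposition}\label{prop:inv}
Fix $M>0$, and let $\Q$ be the probability measure proportional to $W^2\ind_{\{W\le M\}}\cdot\M$. Then $\eta_u/\chi\to1$ in $\Q$-probability.
\end{proposition}

\begin{proof}
We write w.h.p.\ for ``with $\Q$-probability tending to one'', and all $o(\cdot)$ terms are in $\Q$-probability. By Proposition~\ref{prop:W} and \eqref{eq:V},
\begin{equation}\label{eq:norm}
\E_{\ell_0}[W^2;W\le M]\asymp\Xi,\qquad V_{t_0}(\ell_0)\lesssim\Xi .
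\end{equation}
Let $i$ be the ancestor of $u$ at time $0$. Let $\mathcal K$ be the $\sigma$-field generated by $X_0$, $u$ and the whole family of $i$, with the subtrees of the returns of $u$ cut off. Given $\mathcal K$, the other $N-1$ families and the subtrees of the returns are independent BOU under $\Q$. In the absorbed process, we colour \emph{blue} the members of these $N-1$ families. Let $\delta=\tau^{-3}$ and $\Delta=a^{5/2}$.

\step{Step 1: the rest of the population.} By Lemma~\ref{lem:dec} and \eqref{eq:norm}, $\mathcal E$ holds w.h.p. By \eqref{eq:M1}, the law of $X_0$ under $\Q$ has a density $\lesssim1$ with respect to its law under $\P$. Therefore, w.h.p.\ $|Z_0-1|\le\delta^3$, $\sum_jV_\tau(x_j)\le\tau^2\varrho$, and the blue particles satisfy the bound of Lemma~\ref{lem:calm}(i) with $t=\tau$.

Up to time $t_u$, the lineage of $u$ stays below $\ell_0$, and subtrees branch off it at rate $2$. By the maximal inequality, the total weight of the members of family $i$ that do not descend from $u$ stays w.h.p.\ below $N^{-c}$ during $[0,\tau]$.

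We next check that w.h.p.\ \emph{the lineage of $u$ is surviving at time $t_0$ and stays above $b+\delta$ during $[t_0,t_u]$}. By Proposition~\ref{prop:stat}, the particles of the absorbed process that are not surviving at time $t_0$ have expected weight $O(\delta_1)$ on $\mathcal A$. By Lemma~\ref{lem:spine}, they produce on average at most $C\delta_1\tau\bar\pi/h(\ell_0)=o(\M(1))$ breakouts. Also, a spine visits $(b,b+\delta]$ after time $t_0$ and then reaches $\ell_0$ before time $\tau$ with probability at most $C\delta\tau\cdot\tau\bar\pi$. This follows from Lemma~\ref{lem:spine}, the strong Markov property and \eqref{eq:mono}. These lineages also contribute $o(\M(1))$ breakouts.

\step{Step 2: the returns are almost simultaneous.} First, w.h.p.\ $W\ge\tau^3\varrho$, because $\E_{\ell_0}[W^2;W\le\tau^3\varrho]\le2\tau^3\varrho\,h(\ell_0)=o(\Xi)$. By Lemma~\ref{lem:spine}(iii), the probability that a return occurs after time $t_u+t_0$ is negligible. Let $\ell_1$ be the point where $h(\ell_1)=\tau$. By \eqref{eq:mto}, the excursion reaches $\ell_1$ before time $t_u+t_0$ with probability at most $2V_{t_0}(\ell_0)/\tau=o(\Xi)$. So w.h.p.\ neither of these two events occurs.

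Count the pairs of returns before time $t_u+t_0$ that split below $\ell_1$ and whose return times differ by more than $\Delta$. After the split, the two spines are independent and start from the same point. By the many-to-two formula and Lemma~\ref{lem:spine}(iii), the expected number of such pairs, multiplied by $h(d)^2$, is at most $C\tau V_{t_0}(\ell_0)\e^{-c\sqrt a}$. By \eqref{eq:norm}, w.h.p.\ these pairs form a tiny proportion of all pairs. So w.h.p.\ there is a $\mathcal K$-measurable time $t_*\in[t_u,t_u+t_0]$ such that all but a tiny proportion of the returns occur in $[t_*-\Delta,t_*+\Delta]$.

In the absorbed process, we colour \emph{red} the descendants of the returns in this window. By the maximal inequality, the weight of the descendants of the other returns stays w.h.p.\ below a tiny multiple of $W$.

\step{Step 3: the leftmost particle.} At any time, the excursion has at most as many particles as it has returns, that is, at most $M/h(d)\le N\e^{-ca}$. By Steps 1 and 2, the number of particles above $b+\delta/2$ that are neither blue nor red is therefore w.h.p.\ a tiny multiple of $N$, at all times. There are no red particles before $t_u\vee(t_*-\Delta)$. Lemma~\ref{lem:calm}(ii) gives, w.h.p.,
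\begin{equation}\label{eq:m1}
m\le b+\delta\qquad\text{on }[t_0,\ t_u\vee(t_*-\Delta)].
\end{equation}
The total weight of blue and red particles stays w.h.p.\ below $L$, and $Nh(b+a^{1/4})$ exceeds every power of $L$. So there are always fewer than $N$ particles above $b+a^{1/4}$ in the absorbed process. Hence w.h.p.
\begin{equation}\label{eq:m2}
m\le b+a^{1/4}\qquad\text{on }[0,\tau].
\end{equation}
In particular, w.h.p.\ $u$ and its whole excursion survive.

\step{Step 4: the two colours at time $t'=t_*+2\Delta$.} We first show that few coloured particles have been removed by time $t'$. At time $t_0$, the absorbed process has weight $1+o(1)$ and $Z_{t_0}\ge1-\delta_1$. So the blue particles removed by then have weight $o(1)$, and so do their descendants at time $t'$.

By \eqref{eq:m1} and \eqref{eq:m2}, a coloured lineage that is removed later must visit either $(b,b+\delta]$ during $[t_0,\tau]$, or $(b,b+a^{1/4}]$ during $[t_*-\Delta,t']$. By Lemma~\ref{lem:spine} and \eqref{eq:mono}, for the spine of either colour this has probability at most
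\[
C\mu\,(\delta\tau+a^{3/4}+a^{1/4}\Delta)=o(1).
\]
So at time $t'$ the removed blue weight is $o(1)$, and the removed red weight is $o(W)$.

Cover $[b+2a^{1/4},b+a\log a]$ by at most $L^3$ disjoint cells $I$ of length $1/L$. Their union has $\pi$-measure $1-o(1)$. By Lemma~\ref{lem:spine}(i), the spines of both colours have law $\pi$ at time $t'$, up to $o(1)$ in total variation. For the red ones, this uses $a/\sqrt\Delta\to0$.

We now apply \eqref{eq:conc} in each cell, given $\mathcal K$. Its right side is at most $C\tau^2\varrho$ for the blue particles. For the red ones it is $\lesssim\varrho W\le\tau^{-3}W^2$. Let $R(I)$ and $B(I)$ be the surviving red and blue weights in $I$ at time $t'$. We obtain
\[
\sum_I|R(I)-W\pi(I)|=o(W),\qquad\sum_I|B(I)-\pi(I)|=o(1).
\]
Let $\mathcal S$ be the set of surviving coloured particles that lie in the cells at time $t'$. For $j\in\mathcal S$, let $h_j$ be the weight of $j$. Set $c_j=1-\chi$ if $j$ is red, and $c_j=-\chi$ if $j$ is blue. Then, w.h.p.,
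\begin{equation}\label{eq:mixed}
\sum_I\Big|\sum_{j\in I}c_jh_j\Big|=o(W),\qquad\sum_j|c_j|h_j\le CW .
\end{equation}

\step{Step 5: the proportions are preserved after time $t'$.} Let $\mathcal E'$ be the event that $Z_\tau\ge1/2$ and $b<m\le b+a^{1/4}$ on $[t',\tau]$. It holds w.h.p., and depends only on the positions of the surviving particles. For $j\in\mathcal S$, let $\zeta_j$ be $\ind_{\mathcal E'}$ times the fraction of $Z_\tau$ carried by the surviving descendants of $j$.

The coloured particles outside $\mathcal S$ have weight $o(1)$ at time $t'$, and the red ones among them have weight $o(W)$. The same holds for their descendants at time $\tau$, by \eqref{eq:mto}. Together with Steps 1 and 2, this gives
\[
\sum_{j\in\mathcal S}\zeta_j=1+o(1),\qquad\eta_u=\sum_{j\in\mathcal S\text{ red}}\zeta_j+o(W).
\]
It thus suffices to prove that $\sum_jc_j\zeta_j=o(W)$.

We condition on $\mathcal K$ and on the evolution up to time $t'$. The subtrees of the particles of $\mathcal S$ are then independent BOU, and $\zeta_j$ is at most twice the weight at time $\tau$ of the absorbed subtree of $j$. Let $U_{jk}$ be the conditional mean of $\zeta_j\zeta_k$. Then $U_{jk}\le Ch_jh_k$ for $j\ne k$. Moreover $\pi[b+a\log a+1,\infty)\ge1/\tau$ by Lemma~\ref{lem:eigen}, so Lemma~\ref{lem:mom} gives
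\begin{equation}\label{eq:diag}
U_{jj}+h_j^2\le C\tau^2\varrho\,h_j .
\end{equation}
We claim that if $j$ and $j'$ are in the same cell and $k\ne j,j'$, then uniformly
\begin{equation}\label{eq:swap}
|U_{jk}-U_{j'k}|=o(h_jh_k).
\end{equation}
Let $H$ be the event that $j$ and $j'$ meet within time $1/L$, before either of them branches or hits $b+a^{1/4}$. It has probability $1-o(1)$. On $H$, exchange their subtrees at the meeting time. By the strong Markov property, this preserves the law.

If one of the two particles is removed before they meet, then $\mathcal E'$ fails both before and after the exchange. Otherwise the exchange leaves the positions of all surviving particles unchanged. In both cases it swaps $\zeta_j$ and $\zeta_{j'}$ and preserves $\zeta_k$. So $\zeta_j\zeta_k\ind_H$ and $\zeta_{j'}\zeta_k\ind_H$ have the same mean.

Since $\theta\le C$ on $[b+1,\infty)$, the absorbed subtree of $j$ has, at time $t'+1/L$, a weight with second moment at most $Ch_j^2$. By the Cauchy--Schwarz inequality, the mean of $\zeta_j\zeta_k\ind_{H^c}$ is $o(h_jh_k)$. The same holds for $j'$, and \eqref{eq:swap} follows.

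The function $h$ varies by a factor $1+o(1)$ on each cell. So \eqref{eq:mixed} and \eqref{eq:swap} give $|\sum_{j\ne k}c_jU_{jk}|\le o(W)h_k+Ch_k^2$ for each $k$. By \eqref{eq:diag}, the conditional second moment of $\sum_jc_j\zeta_j$ is at most
\[
o(W)\sum_k|c_k|h_k+C\tau^2\varrho\sum_k|c_k|h_k .
\]
This is $o(W^2)$, by \eqref{eq:mixed} and because $W\ge\tau^3\varrho$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
By Proposition~\ref{prop:stat}, Lemma~\ref{lem:calm} and stationarity, $b<m_0\le b+\tau^{-1/20}$ with probability tending to $1$. We conclude by Lemma~\ref{lem:eigen}(ii), since $x_0=\sqrt2/\mu+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\varsigma=c_\gamma\,\Xi\,\M(1)$. By Proposition~\ref{prop:W} and Lemma~\ref{lem:dec}, we have $\varsigma\approx\tau\varrho$ and
\[
\frac{\M(\chi^k)}\varsigma\to\int x^{k-2}\Lambda_\gamma(\dd x)\quad(k\ge2),\qquad\lim_{M\to\infty}\limsup_{N\to\infty}\frac{\M(W>M)}\varsigma=0 .
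\]
Let $\widehat W$ be the weight at time $\tau$ of the descendants of a breakout $u$ in the absorbed process. Up to an event of negligible probability, all returns occur before time $\tau$. Given the excursion, $\widehat W$ then has mean $W(1+O(r\tau))$. Since $V_\tau(d)\le C\tau\varrho\,h(d)$, \eqref{eq:conc} gives, for fixed $M$,
\[
\M\big((\widehat W-W)^2\wedge1;\,W\le M\big)\le C\M(1)\,\tau\varrho\,h(\ell_0)+o(\varsigma)=o(\varsigma),
\]
where we used that $\tau\bar\pi$ is tiny.

On $\mathcal E$ we have $\eta_u\le2\widehat W\wedge1$, so $|\eta_u^k-\chi^k|\le CW^2+C((\widehat W-W)^2\wedge1)$. If in addition $|\eta_u/\chi-1|\le y\le1$, then $|\eta_u^k-\chi^k|\le CyW^2$. Proposition~\ref{prop:inv} therefore yields $\M(|\eta_u^k-\chi^k|;W\le M)=o(\varsigma)$. Letting $M\to\infty$, we get $\M(\eta_u^k)=\M(\chi^k)+o(\varsigma)$.

The error terms in Lemma~\ref{lem:dec} are $\lesssim\varrho$, hence $o(\varsigma)$. So \eqref{eq:crit} holds with $\Lambda=\Lambda_\gamma$, and Proposition~\ref{prop:crit} gives the convergence with $T_N=\tau/\varsigma$. Finally $T_N\approx1/\varrho$, and \eqref{eq:TN} follows from Lemma~\ref{lem:eigen}(iii).
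\end{proof}

\end{document}
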